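\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\fV{\mathfrak V}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\varepsilon}
\def\sd{\mathbin{\triangle}}
\def\Aut{\operatorname{Aut}}
\def\Sym{\operatorname{Sym}}
\def\norm#1{\Vert#1\Vert}
\def\Arh{Arkhangel'ski\u\i}

\begin{document}

\title[The variety generated by free topological groups]
{The variety generated by free topological groups on metrizable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Variety of groups, free topological group, $g$-sequential
group, subadditive measure, unitary representation}

\begin{abstract}
We describe, in $ZFC$, the variety $\fV$ generated by the free
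topological groups on metrizable spaces: it consists of the groups that
are balanced in measure. Consequently, \Arh's question whether $\fV$
contains all topological groups has a positive answer exactly when there
are no $g$-sequential cardinals. In that case every topological group is
a quotient of a closed subgroup of the free topological group on a
metrizable space. We also prove that the free topological group on any
Tikhonov space embeds in a unitary group. Hence every Polish group is a
quotient of a closed subgroup of $U(\ell^2)$, which answers a question
of Kechris. On the other hand, there is a group of weight $\omega_1$
that embeds in no product of $g$-sequential groups, and the
homeomorphism group of a Tikhonov cube of uncountable weight $\tau$ is
not universal for groups of weight $\tau$.
\end{abstract}

\maketitle

\section{Introduction}

A question raised by A.~V.~\Arh\ \cite{A} in 1981 is whether the
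following is true:
\begin{quote}
(A) {\it Every topological group belongs to the variety $\fV$ generated
by the free topological groups on metrizable spaces.}
\end{quote}
Varieties are classes closed under products, subgroups and topological
quotients. We write $F(X)$ for the Markov free topological group on a
Tikhonov space $X$. Groups are Hausdorff unless we say otherwise.

V.~V.~Uspenskij \cite[Theorem 2.13]{U} proved that (A) fails if there is
a $g$-sequential cardinal, for instance a real-valued measurable one. We
determine $\fV$ completely, with no set-theoretic assumption, and find
that such cardinals are the only obstruction.

\begin{definition}[\cite{U}]
A {\it subadditive measure\/} on a set $E$ is a monotone subadditive
function $\mu:P(E)\to[0,1]$ such that $\mu(E_n)\to0$ whenever the sets
$E_n$ decrease to $\emptyset$. The cardinal $|E|$ is
{\it $g$-sequential\/} if some such $\mu$ vanishes on finite sets and
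has $\mu(E)=1$. A topological group is {\it $g$-sequential\/} if all its
sequentially continuous homomorphisms to topological groups are
continuous.
\end{definition}

Monotonicity is used throughout \cite{U}, so we have made it part of the
definition. The $g$-sequential groups are exactly the quotients of the
groups $F(M)$ with $M$ metrizable (\cite{MNPS}; a proof is given in
\cite[Section 4]{U}, see also \cite{Gab}).

\begin{definition}\label{d:bal}
A topological group $G$ is {\it balanced in measure\/} if for every
neighbourhood $U$ of the unity, every subadditive measure $\mu$ on the
set $G$ and every $\e>0$, the set
$$
\bigl\{x\in G:\ \mu\{g\in G: gxg^{-1}\notin U\}<\e\bigr\}
$$
is a neighbourhood of the unity.
\end{definition}

Our main result, Theorem~\ref{t:main}, says that {\it $G\in\fV$ if and
only if $G$ is balanced in measure}. We also characterize the quotients
of closed subgroups of the groups $F(M)$, $M$ metrizable
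(Theorem~\ref{t:stable}). It follows that (A) holds if and only if there
are no $g$-sequential cardinals, and that every topological group is
then such a quotient, as Morris, Nickolas, Pestov and Svetlichny
\cite{MNPS} conjectured (Corollary~\ref{c:A}). The null sets of a
measure witnessing that a cardinal is $g$-sequential form an
$\omega_1$-saturated $\sigma$-ideal. So, by theorems of Ulam and Solovay
(see \cite{J}), $\omega_1$ is not $g$-sequential, and the failure of (A)
is equiconsistent with the existence of a measurable cardinal.

The closest earlier result in the positive direction is conditional. By
\cite{MNPS} and \cite[Section 4]{U}, both (A) and the conjecture just
mentioned hold if there are no sequential cardinals (see \cite{BH} for
their relation to subadditive measures) and if the next assertion is
true.

\smallskip
(F) {\it The natural map $F(X)\to F(Y)$ is a topological embedding
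whenever $X\subset Y$ and the fine uniformity of $Y$ induces that
of~$X$.}
\smallskip

This is a theorem of O.~V.~Sipacheva \cite{S}, but \cite{U} reports
doubts about its proof and does not rely on it. Even with (F) granted,
those arguments do not identify $\fV$ in the presence of large
cardinals. Our description of $\fV$ does not use (F).

Two other routes to (A) are proposed in \cite{U}. The first is the
conjecture

\smallskip
(U) {\it Each group $F(X)$ embeds in the unitary group of some Hilbert
space, taken with the strong operator topology.}
\smallskip

The Abelian analogue is due to Galindo \cite{Gal} for compact $X$ and to
Uspenskij \cite{U0} in general. The non-Abelian problem is posed in
\cite{P,U0} already for compact metric $X$. We prove (U) for all $X$,
and the same construction gives an independent proof of (F)
(Theorem~\ref{t:U}). This answers Kechris's question: every Polish group
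is a quotient of a closed subgroup of $U(\ell^2)$. For Abelian Polish
groups that was shown by Gao and Pestov \cite{GP}.

The second route is the assertion

\smallskip
(G) {\it Each topological group embeds in a $g$-sequential group.}
\smallskip

Its consistency is left open in \cite{U}. We refute it in $ZFC$
(Theorem~\ref{t:G}). We also show that for uncountable $\tau$ the
homeomorphism group $\Aut I^\tau$ of the Tikhonov cube does not contain
all groups of weight $\tau$ (Theorem~\ref{t:cube}); for this problem see
\cite{U,vM}.

Section~2 describes $\fV$, Section~3 treats (U) and (F), and Section~4
treats (G). The three proofs are independent. We do not decide whether
the existence of a $g$-sequential cardinal implies that of a real-valued
measurable one.

\section{The variety $\fV$ consists of the groups balanced in measure}

A {\it seminorm\/} on a group is a function $p\ge0$ with $p(1)=0$ and
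$p(xy^{-1})\le p(x)+p(y)$. Every neighbourhood of the unity in a
topological group contains $\{p<1\}$ for some continuous seminorm
$p\le1$.

The {\it $g$-modification\/} $G_g$ of a topological group $G$ has as a
base at the unity the sets
\begin{equation}\label{e:W}
W=\{x\in G:\mu\{\alpha: x\notin U_\alpha\}<\e\},
\end{equation}
where $\{U_\alpha\}$ is a family of open neighbourhoods of the unity,
$\mu$ is a subadditive measure on its index set, and $\e>0$. The group
is {\it $g$-stable\/} if $G_g=G$. We use the following results of
\cite[Section 2]{U}.
\begin{itemize}
\item[(a)] $G_g$ is a $g$-stable topological group whose topology
refines that of $G$. A continuous homomorphism $G\to G'$ remains
continuous as a map $G_g\to G'_g$.
\item[(b)] All $g$-sequential groups are $g$-stable, and $g$-stability
passes to subgroups and quotients.
\item[(c)] The topology of a group in $\fV$ is the supremum of a
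directed family of $g$-stable, possibly non-Hausdorff, group topologies.
\item[(d)] If $|E|$ is $g$-sequential, the permutation group $\Sym(E)$,
which has weight $|E|$, is not in $\fV$.
\end{itemize}

Fix a topological group $G$. We shall represent $G_g$ as a quotient of a
closed subgroup of a $g$-sequential group. Let $A$ be the set of open
neighbourhoods of the unity in $G$, and put
$S(g)=\{U\in A:g\notin U\}$. For $B_n\subset A$ write $B_n\to\emptyset$
if each element of $A$ lies in only finitely many $B_n$.

Let $H$ be the free group on the symbols $[g,B]$, where $g\in G$ and
$\emptyset\ne B\subset A$. Put $[g,\emptyset]=1$. Give $H$ the finest
group topology in which
\begin{equation}\label{e:seq}
[g_n,B_n]^{-1}[g_n,C_n]\to1\quad\text{whenever}\quad
B_n\sd C_n\to\emptyset ,
\end{equation}
the elements $g_n\in G$ being arbitrary. Let $L$ be the subgroup
generated by the elements $\hat g=[g,S(g)]$, and let $\pi:L\to G$ be the
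homomorphism with $\pi(\hat g)=g$. It is well defined, because
$S(g)=\emptyset$ only for $g=1$.

\begin{proposition}\label{p:H}
The group $H$ is Hausdorff and $g$-sequential, and $L$ is closed in $H$.
\end{proposition}

\begin{proof}
A sequentially continuous homomorphism on $H$ pulls back a group
topology satisfying \eqref{e:seq}, so it is continuous.

For finite $E\subset A$ define an endomorphism of $H$ by
$j_E[g,B]=[g,B\cap E]$. It kills almost all terms of each sequence in
\eqref{e:seq}, so its kernel is open. Given a reduced word $w$ in
letters $[g_i,B_i]^{\pm1}$, choose $E$ so that $B\mapsto B\cap E$ is
injective on the family formed by $\emptyset$, the $B_i$ and the
$S(g_i)$. Then $j_E(w)$ is reduced and of the same length, so $H$ is
Hausdorff. If $w\notin L$, then $B_i\ne S(g_i)$ for some $i$. The letter
$[g_i,B_i\cap E]$ is then not among the generators $[g,S(g)\cap E]$ of
$j_E(L)$. Hence $j_E(w)\notin j_E(L)$, and $L$ is closed.
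\end{proof}

The next proof uses non-crossing pairings, as do Graev's metric and its
variants in \cite{DG} and \cite{S}. Here the cost of a letter will be
monotone in the sequence of pairs that enclose it.

\begin{proposition}\label{p:cont}
The homomorphism $\pi:L\to G$ is continuous.
\end{proposition}

\begin{proof}
Let $p\le1$ be a continuous seminorm on $G$. We construct a continuous
seminorm $N$ on $H$ with $p\circ\pi\le N$ on $L$.

For $t\in G$ and $n\ge0$ let $U_{t,n}=\{x:p(txt^{-1})<2^{-n-1}\}$. For
$B\subset A$ put $r_t(B)=\sup\{2^{-n}:U_{t,n}\in B\}$, where
$\sup\emptyset=0$. Then
\begin{equation}\label{e:dom}
p(tgt^{-1})\le r_t(S(g))\qquad(g\in G).
\end{equation}
For a finite sequence $u$ in $G$ let $\rho_u=\max r_t$, where $t$ runs
over the products of all subsequences of $u$, including the empty one.
The function $\rho_u$ is monotone and subadditive, and
$\rho_u(B_n)\to0$ if $B_n\to\emptyset$. Moreover $\rho_{u'}\le\rho_u$
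when $u'$ is a subsequence of $u$.

Consider a word $w=y_1\cdots y_m$ with $y_i=[g_i,B_i]^{\e_i}$. It need
not be reduced, and $B_i=\emptyset$ is allowed. A {\it scheme\/} on $w$
is a family of disjoint pairs $i<j$, called {\it arcs}, such that
$g_i=g_j$ and $\e_i=-\e_j$, and no two arcs $(i,j)$, $(i',j')$ satisfy
$i<i'<j<j'$. The remaining positions are {\it singles}. The
{\it entry\/} of an arc $(i,j)$ is $g_i^{\e_i}$. The {\it address\/} of
a single or an arc is the sequence of entries of the arcs strictly
enclosing it, listed from the outermost inwards. A single $i$ with
address $u$ costs $\rho_u(B_i)$, and an arc $(i,j)$ with address $u$
costs $\rho_u(B_i\sd B_j)$. Let $N(w)$ be the least total cost of a
scheme on $w$.

We check that $N(w)$ depends only on the element of $H$ represented by
$w$. A letter $[g,\emptyset]^{\pm1}$ can be inserted as a single, and a
pair $yy^{-1}$ as an arc, at no cost. So it is enough to see that
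deletions do not increase $N$.

A single with $B_k=\emptyset$ is simply deleted. If $B_k=\emptyset$ and
$k$ is joined to $i$, make $i$ a single. Its cost is that of the old
arc, and other addresses can only lose an entry.

Now let $y_{k+1}=y_k^{-1}$. If $k$ and $k+1$ are both singles, or form
an arc, delete them. Two cases remain.
\begin{itemize}
\item One of them is a single, and the other is joined to $i$ by an arc
with address $u$. Make $i$ a single. The address of the deleted single
begins with $u$, and $\rho_u(B_i)\le\rho_u(B_i\sd B_k)+\rho_u(B_k)$.
\item They are joined to $i$ and $j$ respectively. Join $i$ to $j$. The
two old arcs are either side by side, with equal addresses and entries,
or nested with no arc between them. The new arc crosses no other arc,
and it has the same address $u$ and the same entry as an outermost one
of the two old arcs. Also
$\rho_u(B_i\sd B_j)\le\rho_u(B_i\sd B_k)+\rho_u(B_k\sd B_j)$.
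\end{itemize}
In both cases every other address is replaced by a subsequence of
itself. Hence the total cost does not increase.

Concatenating and reflecting schemes preserves addresses, so $N$ is a
seminorm on $H$. Let $v=y_1\cdots y_m$ and
$u=(g_1^{\e_1},\dots,g_m^{\e_m})$. The fully nested scheme gives
$$
N(v[g,B]^{-1}[g,C]v^{-1})\le\rho_u(B\sd C).
$$
So the group topology generated by the conjugates of $N$ satisfies
\eqref{e:seq}, and $N$ is continuous.

Finally, take any scheme on $w=\hat g_1^{\e_1}\cdots\hat g_m^{\e_m}$,
and let $t_i$ be the product of the address of a single $i$. Induction
on the nesting shows that $\pi(w)$ is the product, from left to right,
of the elements $t_ig_i^{\e_i}t_i^{-1}$ over all singles. By
\eqref{e:dom}, $p(\pi(w))$ is at most the cost of the scheme.
\end{proof}

\begin{proposition}\label{p:open}
The homomorphism $\pi:L\to G_g$ is continuous, open and onto.
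\end{proposition}

\begin{proof}
The group $L$ is $g$-stable by (b), so continuity follows from (a) and
Proposition~\ref{p:cont}. Let $q\le1$ be a continuous seminorm on $H$.
In the spirit of \cite[Theorem 3.2]{U}, put for $E\subset A$
$$
\mu(E)=\sup\{q([g,B]^{-1}[g,C]):\ g\in G,\ B\sd C\subset E\}.
$$
This function is monotone. If $B\sd C\subset E_1\cup E_2$, there is $B'$
with $B\sd B'\subset E_1$ and $B'\sd C\subset E_2$, so $\mu$ is
subadditive. By \eqref{e:seq}, $\mu(E_n)\to0$ when $E_n$ decreases to
$\emptyset$. Thus $\mu$ is a subadditive measure on $A$. Since
$q(\hat g)\le\mu(S(g))$, the image of $L\cap\{q<1\}$ contains
$\{g:\mu(S(g))<1\}$, which is a set of the form \eqref{e:W}.
\end{proof}

\begin{theorem}\label{t:stable}
The following properties of a topological group $G$ are equivalent:
\begin{enumerate}
\item $G$ is $g$-stable;
\item $G$ is a quotient of a closed subgroup of $F(M)$ for some
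metrizable space $M$;
\item $G$ is a quotient of a subgroup of a $g$-sequential group.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G=G_g$. By Proposition~\ref{p:H} there is a quotient homomorphism
$F(M)\to H$ with $M$ metrizable. The preimage of $L$ is closed and maps
openly onto $L$, hence onto $G$ by Proposition~\ref{p:open}. This proves
$1\Rightarrow2$. The implication $2\Rightarrow3$ is clear, and
$3\Rightarrow1$ is (b).
\end{proof}

We can now describe the variety.

\begin{theorem}\label{t:main}
The following properties of a topological group $G$ are equivalent:
\begin{enumerate}
\item $G\in\fV$;
\item $G$ is balanced in measure;
\item $G$ embeds in a product of $g$-stable groups.
\end{enumerate}
\end{theorem}

\begin{proof}
$1\Rightarrow2$. By (c), a given neighbourhood $U$ of the unity contains
a neighbourhood $U'$ that is open in some coarser $g$-stable group
topology. The set in Definition~\ref{d:bal} contains the set \eqref{e:W}
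built from the family $\{g^{-1}U'g:g\in G\}$. The latter is a
neighbourhood of the unity in that coarser topology.

$2\Rightarrow3$. For a continuous seminorm $p$ on $G$, give $G$ the
group topology generated by the conjugates of $p$, and let $G_p$ be its
Hausdorff quotient. Then $G$ embeds in $\prod_pG_p$. By (a), it suffices
to show that each map $G\to(G_p)_g$ is continuous.

The preimage of a basic neighbourhood contains a set $W$ as in
\eqref{e:W} with
$$
U_\alpha=\{x:\ p(g_i(\alpha)xg_i(\alpha)^{-1})<1/n_\alpha
\text{ for }1\le i\le n_\alpha\}.
$$
Put $g_i(\alpha)=1$ for $i>n_\alpha$, and choose $n$ with
$\mu\{\alpha:n_\alpha>n\}<\e/2$. The formula
$\mu_i(E)=\mu\{\alpha:g_i(\alpha)\in E\}$ defines a subadditive measure
on $G$. The set $W$ contains every $x$ such that
$$
\mu_i\{g:p(gxg^{-1})\ge1/n\}<\e/(2n)\qquad(i=1,\dots,n).
$$
By assumption, these $x$ form a neighbourhood of the unity.

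$3\Rightarrow1$ follows from Theorem~\ref{t:stable}.
\end{proof}

\begin{corollary}\label{c:A}
The following assertions are equivalent:
\begin{enumerate}
\item $\fV$ contains all topological groups;
\item every topological group is a quotient of a closed subgroup of
$F(M)$ for some metrizable space $M$;
\item there are no $g$-sequential cardinals.
\end{enumerate}
If $g$-sequential cardinals exist, the first of them is the least weight
of a group outside $\fV$.
\end{corollary}

\begin{proof}
By (d) and Theorem~\ref{t:stable}, it is enough to show that a group is
$g$-stable if it has a base $\mathcal B$ at the unity whose cardinality
is not $g$-sequential. In \eqref{e:W}, shrink each $U_\alpha$ to a
member of $\mathcal B$, and push $\mu$ forward to $\mathcal B$. Only
countably many points of $\mathcal B$ have positive measure. The rest of
$\mathcal B$ is null, since $|\mathcal B|$ is not $g$-sequential. So
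some finite $\mathcal F\subset\mathcal B$ has a complement of measure
$<\e$, and $W\supset\bigcap\mathcal F$.
\end{proof}

\section{Free topological groups embed in unitary groups}

Call $X\subset Y$ a {\it fine pair\/} if the fine uniformity of $Y$
induces that of $X$. Equivalently, for each continuous pseudometric
$d_0$ on $X$ there is a continuous pseudometric $d$ on $Y$ with
$d\ge\min(d_0,1)$ on $X$. Working on each layer separately, we see that
$X\times\Z\subset Y\times\Z$ is then a fine pair too.

All kernels below are real and symmetric. A kernel $\kappa$ is of
{\it negative type\/} if $\kappa(z,z')=\norm{\xi(z)-\xi(z')}^2$ for some
map $\xi$ into a Hilbert space. By Schoenberg's theorem, $e^{-t\kappa}$
is then positive definite for $t\ge0$. A function $\psi$ on a group is
of negative type if the kernel $\psi(g^{-1}g')$ is, and then $\sqrt\psi$
is a seminorm. For these facts and the GNS construction see
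\cite[Appendix C]{BHV}. For a positive definite kernel $K$ and a finite
formal sum $a=\sum a_zz$ we write
$\norm a_K^2=\sum a_za_{z'}K(z,z')$.

Our aim is to control a given seminorm on $F(X)$ by a continuous
function of negative type. We begin with a lemma that extracts a good
matching from a small Hilbert norm. Put
$$
s_l=4^{-l^2},\qquad \eta_m=s_{2^m},\qquad c=2^{-7},\qquad
f(t)=\sum_{l\ge1}l^{-2}\exp(-lt/s_l)\quad(t\ge0).
$$

\begin{lemma}\label{l:match}
Let $\kappa$ be a kernel of negative type, and let
$a=\sum_{i=1}^nz_i-\sum_{i=1}^nz_i'$, with repetitions allowed. If
$\norm a_{f\circ\kappa}^2<c$, then the $z_i'$ can be reordered so that,
for every $m\ge2$, fewer than $2^{m-2}$ indices $i$ satisfy
$\kappa(z_i,z'_i)>\eta_m$.
\end{lemma}

\begin{proof}
Form the pairs greedily, each time joining a positive and a negative
term with the least $\kappa$ among the unused terms. Let $b(s)$ be the
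number of pairs with $\kappa>s$. Suppose that the conclusion fails, and
take the largest $m\ge2$ with $b(\eta_m)\ge2^{m-2}$.

If $2^k\le i<2^{k+1}$ and $k\ge m$, then
$b(s_{i+1})\le b(\eta_{k+1})<2^{k-1}<i$. In particular, for at least
$2^{m-1}$ integers $l\in[2^m,2^{m+1})$ no pair has
$s_{l+1}<\kappa\le s_l$. Fix such an $l$, and let $\norm\cdot_l$
correspond to the kernel $\exp(-l\kappa/s_l)$. Write $a=a'+a''$, where
$a'$ consists of the $b=b(s_l)$ pairs with $\kappa>s_l$. Then
$2^{m-2}\le b<l$. By the greedy rule, any two terms of $a'$ of opposite
signs have $\kappa>s_l$. Hence
$$
\norm{a'}_l^2\ge2b-2b^2e^{-l}\ge b .
$$
Since $\norm{z-z'}_l^2\le2l\kappa(z,z')/s_l$, we can group the pairs of
$a''$ by the intervals $(s_{i+1},s_i]$ and obtain
$$
\norm{a''}_l\le\sum_{i>l}i\sqrt{2ls_i/s_l}
\le\sum_{i\ge5}i\sqrt{2i}\;2^{1-2i}<\frac12 .
$$
Thus $\norm a_l^2\ge b/4\ge2^{m-4}$. Summing over these $l$ gives
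$\norm a^2_{f\circ\kappa}\ge2^{m-1}4^{-m-1}2^{m-4}=c$, a contradiction.
\end{proof}

We need some notation for the Cayley graph of $F(Y)$. The {\it edge\/}
$(g,y)\in F(Y)\times Y$ goes from $g$ to $gy$ and has {\it label\/} $y$.
Adjoin to the set of edges a point $*$, fixed by the left action of
$F(Y)$. A word $w=y_1^{\e_1}\cdots y_n^{\e_n}$ traces a path from $1$ to
$w$ along edges $e_1,\dots,e_n$. Put
$$
\partial w=\sum_{i=1}^n\e_i(e_i-*).
$$
This is a form of the Fox derivative. It depends only on the element $w$
of $F(Y)$, and $\partial(uv)=\partial u+u\,\partial v$. Hence
$w\mapsto\norm{\partial w}_K^2$ is of negative type for every invariant
positive definite kernel $K$.

Let $\deg:F(Y)\to\Z$ be the homomorphism sending each $y\in Y$ to $1$.
If each edge $(g,y)$ is relabelled by $(y,\deg g)$, the path of an
element $t$ of degree $0$ spells an element $\tilde t\in F(Y\times\Z)$.
The map $t\mapsto\tilde t$ is a homomorphism on $\ker\deg$ (the
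Reidemeister--Schreier rewriting). Suppose that $(g,y)$ precedes
$(g',y')$ on a path of length $n$ and that $t=g^{-1}g'$ has degree $0$.
Then
\begin{equation}\label{e:inner}
\tilde t=(y,0)^{a}\,u\,(y',0)^{-b},\qquad a,b\in\{0,1\},
\end{equation}
where $u$ is the word of length at most $n-2$ read strictly between the
two edges.

\begin{proposition}\label{p:psi}
Let $X\subset Y$ be a fine pair, and let $p$ be a continuous seminorm on
$F(X)$. There is a continuous function $\psi$ of negative type on $F(Y)$
such that $p(w)<1$ for every $w\in F(X)$ with $\psi(w)<c$.
\end{proposition}

\begin{proof}
The function $\psi$ will be obtained from a kernel on edges, which is in
turn built from functions of the same kind on $F(Y\times\Z)$. We set up
this infinite recursion, show that it converges, and then prove the
estimate by induction on the length of $w$. The index $m$ always ranges
over the integers $\ge2$.

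\smallskip
{\it Step 1: constants.}
Put $\delta_m=4^{-m-1}$, $C=9/c$ and $\theta(t)=f(0)-f(t)$. The function
$\theta$ is continuous and increasing, and $\theta(0)=0$. By convexity
of $f$ we have $|f(t)-f(t')|\le\theta(|t-t'|)$. Given $\beta_r\in(0,1)$,
write
$$
\tau_r=\sum\{2\eta_m:\delta_m<2\beta_r\},\qquad
h_{r,n}(t)=4n^2C\,\theta(\tau_rt).
$$
Since $\tau_r\to0$ as $\beta_r\to0$, we can choose
$\beta_1,\beta_2,\dots$ successively so small that
\begin{equation}\label{e:const}
2\theta(\tau_r)<c/9,\qquad
h_{q,n}\circ h_{q+1,n}\circ\dots\circ h_{r,n}(1)<1/r\quad(q,n\le r).
\end{equation}

\smallskip
{\it Step 2: a tree.}
A {\it node\/} is a quadruple $(Y,X,p,\lambda)$, where $Y,X,p$ are as in
the statement and $\lambda:Y\to[0,1]$ is a continuous function such that
$p(x)\le\lambda(x)$ whenever $x\in X$ and $\lambda(x)<1$. The root, of
generation $1$, consists of the given data and $\lambda\equiv1$.

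We define the children of a node $(Y,X,p,\lambda)$ of generation $r$.
Choose a continuous pseudometric $d$ on $Y$ such that
$$
d(x,x')\ge\min\{1,\ p(x^{-1}x')+p(xx'^{-1})\}\qquad(x,x'\in X).
$$
For each $m$ let $\alpha_m:Y\to[0,1]$ be a continuous function equal to
$1$ where $\lambda\le\delta_m/2$ and to $0$ where $\lambda\ge\delta_m$.
By Stone's theorem, $1-\alpha_m$ is the sum of a locally finite family
of non-zero continuous functions $\phi_\nu\ge0$, $\nu\in J_m$, such that
each set $\{\phi_\nu>0\}$ has $d$-diameter at most $\beta_r\delta_m$. We
take the index sets $J_m$ disjoint. Pick $y_\nu\in\{\phi_\nu>0\}$, in
$X$ if possible.

Each $\nu\in J_m$ gives a child
$(Y\times\Z,X\times\Z,p_\nu,\lambda_\nu)$ of generation $r+1$. Here
$$
\lambda_\nu(y,0)=\min\{1,d(y,y_\nu)/\delta_m\},\qquad
\lambda_\nu(y,k)=1\quad(k\ne0).
$$
If $y_\nu\notin X$, put $p_\nu=0$. Otherwise define a continuous
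homomorphism $\sigma:F(X\times\Z)\to F(X)$ by
$\sigma(x,k)=y_\nu^kxy_\nu^{-k-1}$, and put
$$
p_\nu(u)=\delta_m^{-1}
\bigl(p(\sigma(u))+p(y_\nu^{-1}\sigma(u)y_\nu)\bigr).
$$
In this case $\sigma(\tilde t)=t$ for every $t\in F(X)$ of degree $0$,
and
$$
p_\nu(x,0)=\delta_m^{-1}\bigl(p(xy_\nu^{-1})+p(y_\nu^{-1}x)\bigr).
$$
So the child is indeed a node. Note that
\begin{equation}\label{e:small}
\phi_\nu(y)>0\ \Longrightarrow\ \lambda_\nu(y,0)\le\beta_r .
\end{equation}

\smallskip
{\it Step 3: the recursion.}
Suppose that a function $\psi_\nu$ of negative type on $F(Y\times\Z)$ is
given for each child of a node. Let
$\chi_\nu(t)=\exp(-C\psi_\nu(\tilde t))$ if $\deg t=0$, and
$\chi_\nu(t)=0$ otherwise. This is a positive definite function on
$F(Y)$, being the extension by zero of such a function on a subgroup.
For edges $e=(g,y)$ and $e'=(g',y')$ put
$$
k_m(e,e')=\sqrt{\alpha_m(y)\alpha_m(y')}
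+\sum_{\nu\in J_m}\sqrt{\phi_\nu(y)\phi_\nu(y')}\;\chi_\nu(g^{-1}g').
$$
Treat $*$ as having $\alpha_m=1$ and all $\phi_\nu=0$. Thus
$k_m(e,*)=\sqrt{\alpha_m(y)}$ and $k_m(*,*)=1$. The kernel $k_m$ is
invariant and positive definite, takes values in $[0,1]$, and equals $1$
on the diagonal. Therefore the formulas
\begin{equation}\label{e:rec}
\kappa=\sum_m2\eta_m(1-k_m),\qquad
\psi(w)=\norm{\partial w}_{f\circ\kappa}^2
\end{equation}
define an invariant kernel and a function of negative type. Here
$\sum2\eta_m<1$.

Start with $\psi^0=0$ at all nodes. At each node compute $k_m^{N+1}$,
$\kappa^{N+1}$ and $\psi^{N+1}$ from the functions $\psi^N$ of its
children. By induction on $N$, every map
\begin{equation}\label{e:words}
(y_1,\dots,y_n)\mapsto\psi^N(y_1^{\e_1}\cdots y_n^{\e_n})
\end{equation}
is continuous on $Y^n$. Indeed, the degrees that occur depend only on
the signs, the sums over $\nu$ are locally finite, and the series for
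$\kappa$ converges uniformly.

\smallskip
{\it Step 4: convergence.}
Let
$$
\Delta_r(n)=\limsup_{N,N'\to\infty}\ \sup
\bigl|k_m^N(e,e')-k_m^{N'}(e,e')\bigr|\ \le1 .
$$
The supremum is over all nodes of generation $r$, all $m$, and all edges
$e,e'$ lying on a common path of length at most $n$. We prove by
induction on $n$ that $\Delta_r(n)=0$ for all $r$. For $n\le1$ this is
trivial.

Let $e=(g,y)$ precede $e'=(g',y')$, and put $t=g^{-1}g'$. If
$\deg t\ne0$, then $k_m^N(e,e')$ does not depend on $N$. Otherwise
$$
\bigl|k_m^{N+1}(e,e')-k_m^{N'+1}(e,e')\bigr|\le
C\sup\bigl|\psi_\nu^N(\tilde t)-\psi_\nu^{N'}(\tilde t)\bigr|,
$$
with the supremum over those $\nu\in J_m$ for which
$\phi_\nu(y)\phi_\nu(y')>0$. The number $\psi_\nu^N(\tilde t)$ is a
signed sum of at most $4n^2$ terms $f(\kappa_\nu^N(z,z'))$. Each of
$z,z'$ is $*$ or an edge of the path of the word \eqref{e:inner}. There
are three kinds of terms.
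\begin{itemize}
\item Terms involving $*$ do not depend on $N$.
\item Terms in which both edges come from $u$ converge uniformly, since
$\Delta_{r+1}(n-2)=0$.
\item In the remaining terms one edge has label $(y,0)$ or $(y',0)$. By
\eqref{e:small}, the child's function $\alpha_j$ equals $1$ at this
label whenever $\delta_j\ge2\beta_r$. For those $j$ the child's value
$k_j^N(z,z')$ does not depend on $N$. The weights $2\eta_j$ of the other
$j$ add up to $\tau_r$.
\end{itemize}
It follows that $\Delta_r(n)\le h_{r,n}(\Delta_{r+1}(n))$. Iterating and
using \eqref{e:const}, we get $\Delta_q(n)<1/r$ for all $r\ge q,n$.
Hence $\Delta_q(n)=0$.

Thus at each node the functions $\psi^N$ converge, uniformly on words of
bounded length, to a function $\psi$ of negative type. The limits
satisfy the recursion of Step~3, and the maps \eqref{e:words} are
continuous for $\psi$ as well. In the GNS representation of $e^{-\psi}$,
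the map from $Y$ to the unitary group is therefore weakly continuous,
hence strongly continuous. By the universal property of $F(Y)$ the
representation is continuous, and so is $\psi$.

\smallskip
{\it Step 5: the estimate.}
Let $\nu$ be a child of a node of generation $r$, and let
$\phi_\nu(y)>0$. By \eqref{e:small}, an edge $z$ with label $(y,0)$ has
$\kappa_\nu(z,*)\le\tau_r$. So
\begin{equation}\label{e:end}
\psi_\nu(y,0)=2\theta(\kappa_\nu(z,*))<c/9 .
\end{equation}

We prove, for all nodes at once and by induction on the length $n$ of
$w\in F(X)$, that $\psi(w)<c$ implies $p(w)<1$. The case $n=0$ is
trivial. Put $D(g,x)=p(gx)-p(g)$ and $D(*)=0$. Then
$p(w)=\sum\e_iD(e_i)$. We claim that for $z,z'\in\{*,e_1,\dots,e_n\}$
\begin{equation}\label{e:claim}
\kappa(z,z')\le\eta_m\ \Longrightarrow\ |D(z)-D(z')|\le5\delta_m .
\end{equation}

We may assume that $z\ne z'$. By \eqref{e:rec}, $k_m(z,z')\ge1/2$.
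Suppose first that $\alpha_m$ is positive at both $z$ and $z'$. If
$z=(g,x)$, then $|D(z)|\le p(x)\le\lambda(x)<\delta_m$. The same bound
holds for $*$ and for $z'$, and the claim follows.

Otherwise $z=(g,x)$ and $z'=(g',x')$ are edges, say with $z$ preceding
$z'$. Put $t=g^{-1}g'$. For some $\nu\in J_m$ we have
$\phi_\nu(x)\phi_\nu(x')>0$ and $\chi_\nu(t)\ge1/2$. Hence $y_\nu\in X$,
$\deg t=0$ and $\psi_\nu(\tilde t)<c/9$. Write $\tilde t$ as in
\eqref{e:inner}. Since $\sqrt{\psi_\nu}$ is a seminorm, \eqref{e:end}
gives $\psi_\nu(u)<c$. So $p_\nu(u)<1$ by the inductive hypothesis. By
\eqref{e:small}, the letters $(x,0)$ and $(x',0)$ have $p_\nu<1$.
Therefore $p_\nu(\tilde t)<3$, that is,
$p(t)+p(y_\nu^{-1}ty_\nu)<3\delta_m$. Also
$p(x^{-1}y_\nu)\le\delta_m$ and $p(y_\nu^{-1}x')\le\delta_m$.
Consequently
$$
|D(z)-D(z')|\le p(t)+p(x^{-1}tx')\le5\delta_m ,
$$
and \eqref{e:claim} is proved.

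Now apply Lemma~\ref{l:match} to $\partial w$, which has $n$ positive
and $n$ negative terms. No pair has $\kappa>\eta_2$, and fewer than
$2^{m-1}$ pairs have $\eta_{m+1}<\kappa\le\eta_m$. Pairs with $\kappa=0$
have equal values of $D$, by \eqref{e:claim}. Thus
$$
p(w)\le\sum_{m\ge2}2^{m-1}\cdot5\delta_m=\frac5{16}<1 .
$$
The function $\psi$ at the root is as required.
\end{proof}

\begin{theorem}\label{t:U}
For every Tikhonov space $X$ the group $F(X)$ is isomorphic to a
topological subgroup of the unitary group of a Hilbert space. For every
fine pair $X\subset Y$ the natural map $F(X)\to F(Y)$ is a topological
embedding.
\end{theorem}

\begin{proof}
The second assertion is immediate from Proposition~\ref{p:psi}. For the
first, take $Y=X$. Each neighbourhood of the unity contains a set
$\{e^{-\psi}>e^{-c}\}$ with $e^{-\psi}$ continuous and positive
definite. The direct sum of the corresponding GNS representations is a
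topological embedding.
\end{proof}

\begin{corollary}
Every topological group is a quotient of a subgroup of a unitary group.
Every Polish group is a quotient of a closed subgroup of $U(\ell^2)$.
\end{corollary}

\begin{proof}
A group $G$ is a quotient of $F(G)$. By \cite[Proposition 4.2]{U0}, the
second assertion holds if the free topological group on the space of
irrationals embeds in a unitary group.
\end{proof}

\section{Not every group embeds in a $g$-sequential group}

Let $V$ be the Banach space of continuous real functions on $\omega_1$
that vanish from some point on, with the supremum norm. Its weight is
$\omega_1$. For $a=(a_1,\dots,a_n)\in\omega_1^n$ put
$$
x_a=\frac1n\sum_{i=1}^n\mathbf 1_{[0,a_i]}\in V .
$$
Define {\it small\/} subsets of $\omega_1^n$ by induction. For $n=0$
only the empty set is small. For $n>0$ a set $A$ is small if its
sections $\{b:(\alpha,b)\in A\}$ are small for all but countably many
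$\alpha$. The small sets form a proper $\sigma$-ideal. The other sets
are called {\it large}, and essential suprema and infima refer to this
ideal.

The next lemma is a variant of the interlacing argument by which Kalton
\cite{K} proved that $C[0,\omega_1]$ does not embed uniformly in
$\ell^\infty$; see also \cite{PHK}.

\begin{lemma}\label{l:K}
If $A\subset\omega_1^n$ and $B\subset\omega_1^m$ are large and
$1\le n\le m$, then $\norm{x_a-x_b}\le1/n$ for some $a\in A$ and
$b\in B$.
\end{lemma}

\begin{proof}
List the fractions $i/n$ ($1\le i\le n$) and $j/m$ ($1\le j\le m$) in
non-decreasing order. Choose the coordinates $a_i$ and $b_j$ in this
order, each greater than all the preceding ones, keeping the sections of
$A$ and $B$ large. Then $a\in A$ and $b\in B$. For $\gamma<\omega_1$,
the coordinates less than $\gamma$ correspond to an initial segment of
the list. Let $s$ be its last fraction, or $0$ if it is empty. Both
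$1-x_a(\gamma)$ and $1-x_b(\gamma)$ lie in $[s-1/n,s]$.
\end{proof}

Let $\Gamma$ be the group of continuous functions $\omega_1\to\{1,-1\}$,
with the topology of uniform convergence on the intervals $[0,\alpha]$.
It acts continuously on $V$ by multiplication. The semidirect product
$G=V\rtimes\Gamma$ is a topological group of weight $\omega_1$, so it
lies in $\fV$ by Corollary~\ref{c:A}. The next theorem therefore shows
that quotients cannot be omitted when $\fV$ is generated from the
$g$-sequential groups.

\begin{theorem}\label{t:G}
The group $G=V\rtimes\Gamma$ does not embed in any product of
$g$-sequential groups. In particular, {\rm(G)} is false.
\end{theorem}

\begin{proof}
Suppose that it does. Finite products of $g$-sequential groups are
$g$-sequential \cite[Theorem 3.2]{U}. So there are a $g$-sequential
group $H$, a continuous homomorphism $j:G\to H$ and a continuous
seminorm $q\le1$ on $H$ such that $q(j(v,\sigma))<1$ implies
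$\norm v<1$. For $h\in H$ put
$$
Q_a(h)=q\bigl(j(x_a)^{-1}h\,j(x_a)\bigr),\qquad
\bar q(h)=\limsup_{m\to\infty}\
\operatorname*{ess\,sup}_{a\in\omega_1^m}Q_a(h).
$$
Then $\bar q$ is a seminorm on $H$. The numbers
$\e_n=\sup\{q(j(v)):v\in V,\ \norm v\le1/n\}$ tend to $0$, and
$|Q_a-Q_b|\le2\e_n$ whenever $\norm{x_a-x_b}\le1/n$. By
Lemma~\ref{l:K}, if $Q_a(h)\le\e$ for all $a$ in a large subset of
$\omega_1^n$, then $\bar q(h)\le\e+2\e_n$.

Let $h_k\to1$ in $H$, and fix $\e>0$ and $n$. We have $Q_a(h_k)\to0$ for
each $a\in\omega_1^n$. Since the small sets form a $\sigma$-ideal, the
set $\{a:Q_a(h_k)\le\e\text{ for all }k\ge k_0\}$ is large for some
$k_0$. Hence $\limsup_k\bar q(h_k)\le\e+2\e_n$. Thus $\bar q$ is
sequentially continuous. On a $g$-sequential group such a seminorm is
continuous \cite[Proposition 3.1]{U}.

Let $\sigma_\alpha\in\Gamma$ be equal to $1$ on $[0,\alpha]$ and to $-1$
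elsewhere. The net $(\sigma_\alpha)$ converges to the unity. In $G$ we
have
$$
x_a^{-1}\sigma_\alpha x_a=(\sigma_\alpha x_a-x_a,\ \sigma_\alpha).
$$
If all $a_i>\alpha$, which is the case outside a small set, the first
coordinate has norm $2$. Therefore $\bar q(j(\sigma_\alpha))=1$ for
every $\alpha$. This contradicts the continuity of $\bar q$.
\end{proof}

The last result is in essence an application of Kalton's theorem quoted
above. We deduce it directly from the lemma.

\begin{theorem}\label{t:cube}
The additive group of $V$ does not embed in $\Aut I^\tau$, with the
compact-open topology, for any $\tau$. Hence for uncountable $\tau$ the
group $\Aut I^\tau$ is not universal for topological groups of weight at
most $\tau$.
\end{theorem}

\begin{proof}
Suppose that $V$ is a topological subgroup of $\Aut I^\tau$. There are a
projection $P$ of $I^\tau$ onto finitely many coordinates and a number
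$\e>0$ such that $\norm{P\circ v-P}_\infty\le\e$ implies $\norm v<1$.
Choose $n$ so that $\norm v\le1/n$ implies
$\norm{P\circ v-P}_\infty\le\e$. Note that
$\norm{P\circ v-P\circ v'}_\infty=\norm{P\circ(v-v')-P}_\infty$.

Each map $P_a=P\circ x_a$, $a\in\omega_1^n$, depends on countably many
coordinates, so together they depend on at most $\omega_1$ coordinates.
As $I^{\omega_1}$ is separable, there is a countable set
$T\subset I^\tau$ such that
$\norm{P_a-P_b}_\infty=\sup_{t\in T}\norm{P_a(t)-P_b(t)}_\infty$ for all
$a,b$.

Fix $t\in T$ and a coordinate of $P_a(t)$, and regard it as a function
of $a$. By Lemma~\ref{l:K}, its essential supremum and essential infimum
differ by at most $\e$. After discarding countably many small sets we
obtain a set $A\subset\omega_1^n$, with small complement, such that
$\norm{P_a-P_b}_\infty\le\e$ for all $a,b\in A$. Thus
$\norm{x_a-x_b}<1$ on $A$. But $A$ contains tuples $a,b$ with
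$\max_i a_i<\min_i b_i$, and for them $\norm{x_a-x_b}=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} A.~V.~\Arh, {\it Classes of topological groups}, Russian
Math. Surveys {\bf 36} (1981), no.~3, 151--174.

\bibitem{BH} B.~Balcar and M.~Hu\v sek, {\it Sequential continuity and
submeasurable cardinals}, Topology Appl. {\bf 111} (2001), 49--58.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, {\it Kazhdan's
Property (T)}, Cambridge University Press, 2008.

\bibitem{DG} L.~Ding and S.~Gao, {\it New metrics on free groups},
Topology Appl. {\bf 154} (2007), 410--420.

\bibitem{Gab} S.~S.~Gabriyelyan, {\it Topologies on groups determined by
sets of convergent sequences}, arXiv:1101.2754.

\bibitem{Gal} J.~Galindo, {\it On unitary representability of
topological groups}, Math. Z. {\bf 263} (2009), 211--220.

\bibitem{GP} S.~Gao and V.~Pestov, {\it On a universality property of
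some abelian Polish groups}, Fund. Math. {\bf 179} (2003), 1--15.

\bibitem{J} T.~Jech, {\it Set Theory}, 3rd ed., Springer, 2003.

\bibitem{K} N.~J.~Kalton, {\it Lipschitz and uniform embeddings into
$\ell_\infty$}, Fund. Math. {\bf 212} (2011), 53--69.

\bibitem{vM} J.~van Mill, {\it A universal $P$-group of weight
$\aleph$}, arXiv:2510.15855.

\bibitem{MNPS} S.~Morris, P.~Nickolas, V.~Pestov and S.~Svetlichny,
unpublished manuscript, as reported in \cite{U}.

\bibitem{PHK} J.~Pelant, P.~Holick\'y and O.~F.~K.~Kalenda, {\it $C(K)$
spaces which cannot be uniformly embedded into $c_0(\Gamma)$}, Fund.
Math. {\bf 192} (2006), 245--254.

\bibitem{P} V.~Pestov, {\it Forty-plus annotated questions about large
topological groups}, arXiv:math/0512564.

\bibitem{S} O.~V.~Sipacheva, {\it Free topological groups of spaces and
their subspaces}, Topology Appl. {\bf 101} (2000), 181--212.

\bibitem{U0} V.~V.~Uspenskij, {\it Unitary representability of free
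abelian topological groups}, Appl. Gen. Topol. {\bf 9} (2008), 197--204;
arXiv:math/0604253.

\bibitem{U} V.~V.~Uspenskij, {\it Real-valued measurable cardinals and
sequentially continuous homomorphisms}, arXiv:2108.09839.

\end{thebibliography}

\end{document}
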